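\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Temp}{Temp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\newcommand{\G}{\widetilde G}
\newcommand{\bN}{\overline N}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\A}{\mathbb A}

\begin{document}
\title{Plancherel formula on $O_n\backslash GL_n$}
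\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a homogeneous spherical variety of a split reductive group $G$ over a $p$-adic field $F$. Sakellaridis and Venkatesh \cite{SV} predict that the spectrum of $L^2(X)$ is a functorial transfer of the tempered spectrum of another group $G_X$. Explicit formulas of this kind were obtained by Duhamel \cite{Du} for $GL_n\times GL_n\backslash GL_{2n}$ and by Lapid and Offen \cite{LO} for symplectic forms. Beuzart-Plessis obtained them for $GL_n(F)\backslash GL_n(E)$ \cite{BP1} and for Hermitian forms \cite{BP2}.

The prediction excludes varieties with a spherical root of type N. The basic excluded case is the space of quadratic forms,
\[
X=\{x\in GL_n(F):{}^tx=x\}=\bigsqcup_x O(x)\backslash GL_n(F),
\]
whose spherical roots are all of this type. Delorme's theorem \cite{De} reduces $L^2(X)$ to discrete spectra, but does not determine them. Zou \cite{Zou} found the distinguished supercuspidal representations for odd $p$. Jacquet \cite{J1} proposed, in a global setting, that $X$ is governed by the metaplectic double cover $\G$ of $G=GL_n(F)$.

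We prove that this cover plays the role of $G_X$. For an irreducible genuine representation $\sigma$ of $\G$, let $\Wh(\sigma)$ be its finite-dimensional space of Whittaker coinvariants. Let $\Sh(\sigma)$ be its Shimura lift, a generic representation of $G$ (see Section~\ref{results}). Let $d\mu$ be the Plancherel measure on the genuine tempered dual $\Temp(\G)$.

\begin{theorem}\label{A}
For every $n$ and every $p$-adic field $F$, there is an isomorphism of unitary representations of $G$
\[
L^2(X)\simeq\int^\oplus_{\Temp(\G)}\Sh(\sigma)\otimes\End(\Wh(\sigma))\,d\mu(\sigma).
\]
\end{theorem}

It follows from an explicit formula. Say that $\Phi\in C_c^\infty(X)$ and a genuine $f\in C_c^\infty(\G)$ \emph{match} if their normalized Kloosterman integrals \eqref{Omega} are equal. Every $\Phi$ has a match $f$. Put $f^\vee(g)=f(g^{-1})$, and let $\beta_\sigma(\Phi)\in\End(\Wh(\sigma))$ be the image of $\sigma(f^\vee)\in\sigma\otimes\sigma^\vee$ in the Whittaker coinvariants. It does not depend on $f$. With $P$ the mirabolic subgroup and $R$ right translation, set
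\[
(\Phi_1,\Phi_2)_\sigma=\int_{N\backslash P}\tr\bigl(\beta_\sigma(R(p)\Phi_1)\,\beta_\sigma(R(p)\Phi_2)^*\bigr)\,dp .
\]

\begin{theorem}\label{B}
For almost all $\sigma$, the functions $g\mapsto\beta_\sigma(R(g)\Phi)$ lie in the Whittaker model of $\Sh(\sigma)$ tensored with $\End(\Wh(\sigma))$, and the form $(\cdot,\cdot)_\sigma$ is finite and $G$-invariant. Moreover
\[
(\Phi_1,\Phi_2)_{L^2(X)}=\int_{\Temp(\G)}(\Phi_1,\Phi_2)_\sigma\,d\mu(\sigma).
\]
\end{theorem}

The integral formula will come from Fourier inversion. The difficulty is to show that its terms are $G$-invariant, and to identify them. Since $\Wh(\sigma)$ is not one-dimensional, global Bessel distributions do not factor into local ones, as they do in the Hermitian case. We get around this by working with Bernstein centres. For $z$ in the Bernstein centre of $G$, the function $z^\sharp(\sigma)=z(\Sh(\sigma))$ will be seen to lie in that of $\G$.

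\begin{theorem}\label{C}
If $\Phi$ matches $f$, then $z\Phi$ matches $z^\sharp f$.
\end{theorem}

The proof is global, and uses the comparison of trace formulas set up by Jacquet \cite{J1} and Mao \cite{Mao}. For this comparison, Offen \cite{Of} proved an inversion formula on symmetric matrices, and Do \cite{Do} proved the fundamental lemma for the unit element. The further results on orbital integrals that we need are proved in full in Sections~\ref{fourier} and~\ref{transfer}. They are auxiliary, and we claim no priority for them. Their strategy, including the uncertainty principle, is that of Jacquet's work on Hermitian matrices \cite{J2,J3}; see also \cite{MaW}.

Section~\ref{kirillov} interprets Kloosterman integrals as a multiplicity space. Section~\ref{global} compares the trace formulas. Section~\ref{shimura} constructs $\Sh$ and proves Theorem~\ref{C}, and Section~\ref{planch} deduces the Plancherel formulas.

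\subsection{Notation}
We write $\cO$, $\fp=(\varpi)$, $q$ and $\val$ for the integers, the maximal ideal, the residue cardinality and the valuation of $F$. Fix a non-trivial character $\psi$ of $F$. The situation is \emph{unramified} if $q$ is odd and $\psi$ has conductor $\cO$.

In $G=G_n$, let $T$ be the diagonal torus and $N$, $\bN$ the upper and lower unipotent groups. Let $P=P_n$ consist of the matrices with last row $(0,\dots,0,1)$. Put $K=GL_n(\cO)$, $\nu=|\det|$ and $\delta(a)=\prod|a_i|^{n+1-2i}$, and let $w_0$ be the antidiagonal permutation matrix. We set $\psi(u)=\psi(\sum u_{i,i+1})$ on $N$ and $\psi(\bar u)=\psi(\sum\bar u_{i+1,i})$ on $\bN$. The action on $X$ is $x\cdot g={}^tgxg$. A matrix is \emph{regular} if its upper left minors $\Delta_1,\dots,\Delta_n$ are non-zero.

The Weil index is normalized by $\gamma(1)=1$ and
\begin{equation}\label{gauss}
\int_F\psi(bt^2+2b't)\,dt=\gamma_0\gamma(b)|2b|^{-1/2}\psi(-b'^2/b),
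\end{equation}
the integral being taken over any large enough ball. The number $\gamma(b)$ depends on the square class of $b$. In terms of the Hilbert symbol, $\gamma(bb')=\gamma(b)\gamma(b')(b,b')$ and $\gamma(b)^2=(b,-1)$. If $x\in X$ is equivalent to $a\in T$, put
\[
\Gamma(x)=\prod\gamma(a_i),\qquad \varrho(x)=\Gamma(x)^{-n}\gamma(\det x).
\]
These are $G$-invariant functions. On $T$ we also use $\kappa(a)=\prod\gamma(a_i)^{n-i}$.

To define $\G$, pull back the Matsumoto double cover of $SL_{n+1}(F)$ by $g\mapsto\mathrm{diag}(g,\det g^{-1})$ and twist the product by $(\det g,\det g')$. This is the cover of \cite{KP} with $c=0$. Unipotent subgroups lift uniquely. Let $x_{ij}(t)$ be the elementary matrices, and put
\[
w_i(t)=x_{i,i+1}(t)x_{i+1,i}(-1/t)x_{i,i+1}(t),\qquad w_i=w_i(1).
\]
Let $e_i(t)$ be the Steinberg element $h_{i,n+1}(t)$. By \cite[\S9]{Mi}, each $e_i$ is a homomorphism, $w_i$ commutes with $e_j$ for $j\ne i,i+1$, and
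\begin{equation}\label{stein}
e_i(s)e_j(t)=(s,t)\,e_j(t)e_i(s)\ \ (i\neq j),\qquad w_ie_{i+1}(t)w_i^{-1}=e_i(t).
\end{equation}
The section $\bt(a)=e_n(a_n)\cdots e_1(a_1)$ satisfies $\bt(d)\bt(a)=\prod_{i<j}(d_i,a_j)\,\bt(da)$. In the unramified case, $K$ lifts to the group generated by the $x_{ij}(\cO)$ and the $e_i(\cO^\times)$.

Put $\cS(X)=C_c^\infty(X)$ and $Y=\bN\backslash G$. Let $\cS(Y)$ be the space of smooth genuine functions $W$ on $\G$, compactly supported modulo $\bN$, with $W(\bar ug)=\psi(\bar u)^{-1}W(g)$. Let $L^2(Y)$ be its completion. Every such $W$ has the form $W_f(g)=\int_{\bN}f(\bar ug)\psi(\bar u)\,d\bar u$. For $a\in T$ define
\begin{equation}\label{Omega}
\begin{split}
\Omega\Phi(a)&=\delta(a)^{1/4}\int_N\Phi(a\cdot u)\psi(u)^2\,du,\\
\Omega W(a)&=\kappa(a)\delta(a)^{1/2}\int_NW(\bt(a)u)\psi(u)\,du .
\end{split}
\end{equation}
We say that $\Phi$ matches $W=W_f$, or $f$, if $\Omega\Phi=\Omega W$. The same integrals without the character are written $\Omega^0$. Put $\chi=\psi^{-2}$ when working with $G$ and $\chi=\psi^{-1}$ when working with $\G$, so that $\Omega R(u)=\chi(u)\Omega$. We take $\Wh(\sigma)=\sigma_{N,\chi}$.

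Except for $K$, these definitions also make sense over $\mathbb R$ and $\mathbb C$. Over any local field, the functions with regular support on either side have all of $C_c^\infty(T)$ as their Kloosterman integrals.

\subsection{Measures}
The measure on $F$ is self-dual, and $N$, $\bN$ carry the product measures. We use $d^\times a=\prod da_i/|a_i|$ on $T$ and $\delta(a)\,d\bar u\,d^\times a\,du$ on $G$. On $X$ we use
\[
dx=|\det x|^{-(n+1)/2}\prod_{i\le j}dx_{ij}=\delta(a)^{1/2}\,d^\times a\,du\qquad(x=a\cdot u).
\]
The right invariant measure on $N\backslash P$ is dual to $du$ with respect to $\chi$; this means that the Fourier transforms in Lemma~\ref{parseval} are unitary. For Hecke operators only, $K$ has volume $1$. The measure $d\mu$ is defined by $\|f\|^2=\int\|\sigma(f^\vee)\|_{HS}^2\,d\mu(\sigma)$, see \cite{Li}.

\subsection{Results}\label{results}
Let $\cP$ be the set of supercuspidal representations of all the $G_m$. Let $\widetilde\cP$ be the set of genuine supercuspidal representations of all the $\G_m$, taken modulo twists by quadratic characters. An irreducible representation has a cuspidal support, written $\supp$, in $\mathbb N[\cP]$ or $\mathbb N[\widetilde\cP]$ (Section~\ref{shimura}). The Satake parameter of an unramified representation with support $\sum\eta_i$ is $(\eta_i(\varpi))_i$ for $G$, and $(\eta_i(\varpi)^2)_i$ for $\G$. By an automorphic representation we mean an irreducible subquotient of one induced from a cuspidal representation.

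\begin{theorem}\label{D}
There is a unique additive map $\Sh:\mathbb N[\widetilde\cP]\to\mathbb N[\cP]$ with the following property. Let $k$ be a number field with a single place $v$ above $p$, and $k_v=F$. If automorphic representations $\widetilde\Pi$ of $\G_m(\A)$ and $\Pi$ of $G_m(\A)$ have the same Satake parameters almost everywhere, then $\supp\Pi_v=\Sh(\supp\widetilde\Pi_v)$. The map preserves the rank, and $\Sh(\rho\nu^s)=\Sh(\rho)\nu^{2s}$.
\end{theorem}

We define $\Sh(\sigma)$ as the unique generic representation with support $\Sh(\supp\sigma)$ \cite{Ze}. It therefore agrees with the lift of Flicker and Kazhdan \cite{FK} wherever their local and global lifts are known to be compatible. We neither use nor reprove their character identities. Theorem~\ref{A} has the following consequence, valid also for $p=2$.

\begin{corollary}\label{E}
For $\pi$ supercuspidal,
\[
\dim\Hom_G(\cS(X),\pi)=\sum_{\Sh(\sigma)=\pi}(\dim\Wh(\sigma))^2 .
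\]
\end{corollary}

\section{Kirillov models}\label{kirillov}

Let $\cH$ be a separable unitary representation of $G$, or a genuine one of $\G$. In the second case $P$ stands for its inverse image and functions on it are genuine. By Mackey theory, $\tau=L^2(N\backslash P,\chi)$ is irreducible. Write the $\tau$-isotypic part of $\cH|_P$ as $\tau\widehat\otimes\cM(\cH)$. The component of a smooth vector $\xi$ is a locally constant function $P\to\cM(\cH)$, and we let $\omega(\xi)$ be its value at $1$.

The map $\omega$ is bounded on the vectors fixed by a given open subgroup. By Schur's lemma, a bounded intertwining operator $A$ induces a bounded operator $\cM(A)$ with $\omega A=\cM(A)\omega$. These constructions commute with direct integrals.

\begin{lemma}\label{coinv}
If $V\subset\cH$ is a dense smooth subrepresentation, then $\omega$ embeds $V_{N,\chi}$ densely in $\cM(\cH)$. In particular $\cM(\sigma)=\Wh(\sigma)$ for irreducible $\sigma$.
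\end{lemma}

\begin{proof}
The components of the vectors of $V$ take values in $\omega(V)$, which is therefore dense. By Mackey theory, $\cH|_P$ is a sum of $n$ pieces. The $r$-th is obtained from a representation of $G_{n-r}$ by inflation to $P_{n-r+1}$ and $r-1$ inductions, and the last is the $\tau$-isotypic part. So $V$ embeds in the sum of the corresponding smooth non-compact inductions. Taking coinvariants is exact, kills the first $n-1$ of these, and is evaluation at $1$ on the last \cite[3.2]{BZ2}. Only unipotent subgroups are involved, so this applies to $\G$.
\end{proof}

\begin{lemma}\label{parseval}
The representations $L^2(X)$ and $L^2(Y)$ are $\tau$-isotypic for $P$. For both, $\cM=L^2(T)$, and $\omega=\Omega$ on compactly supported functions. In particular
\begin{equation}\label{pars}
\|\Phi\|^2=\int_{N\backslash P}\|\Omega R(p)\Phi\|^2_{L^2(T)}\,dp .
\end{equation}
\end{lemma}

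\begin{proof}
Let $U_r\subset N$ consist of the matrices whose upper left $r\times r$ block is the identity. It acts freely, with closed orbits, on the conull open set where $\Delta_r\cdots\Delta_n\ne0$. The $(U_r,\chi)$-equivariant functions that are square integrable modulo $U_r$ form a unitary representation $\cH_r$ of $P_r$. Here $\cH_n=\cH$, and $\cH_1=L^2(T)$ with the normalization \eqref{Omega}.

The group $G_{r-1}$ permutes the non-trivial characters of $U_{r-1}/U_r=F^{r-1}$ transitively, with stabilizer $P_{r-1}$. Hence the Fourier transform along $F^{r-1}$ identifies $\cH_r$ with the representation induced from $\cH_{r-1}\otimes\chi$. Induction in stages gives $\cH=\tau\widehat\otimes L^2(T)$. For compactly supported $\Phi$ all these integrals converge absolutely, and the resulting function on $P$ is $p\mapsto\Omega R(p)\Phi$.
\end{proof}

By continuity, $\omega=\Omega$ also on the space $\cS^+$ of smooth $L^2$ vectors whose restriction to each set $|\det|=q^j$ has compact support.

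For unitary $\sigma$, a lift of $w_0$ identifies $\sigma^\vee_{\bN,\psi}$ with the conjugate of $\Wh(\sigma)$. So $\sigma(f^\vee)$ has an image
\[
\beta_\sigma(f)\in\sigma_{N,\chi}\otimes\sigma^\vee_{\bN,\psi}=\End(\Wh(\sigma)).
\]
It depends only on the class of $W_f$ in $\cS(Y)_{N,\chi}$, hence only on $\Omega W_f$ by Lemma~\ref{coinv}.

\begin{proposition}\label{kuz}
The map $\Omega W_f\mapsto(\beta_\sigma(f))_\sigma$ extends to a unitary isomorphism $L^2(T)\simeq\int^\oplus\End(\Wh(\sigma))\,d\mu(\sigma)$.
\end{proposition}

\begin{proof}
Apply the proof of Lemma~\ref{parseval} to the left action of $w_0Pw_0$ on the genuine part of $L^2(\G)$. The multiplicity space is $L^2(Y)$, and $\omega(f)=W_f$. Now apply $\cM$ on the left and then on the right to $L^2(\G)=\int^\oplus\sigma\widehat\otimes\sigma^\vee d\mu$, and use Lemma~\ref{coinv}.
\end{proof}

\section{A Fourier inversion formula}\label{fourier}

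Define two kernels on $T\times T$:
\[
J^0(a,p)=\varrho(a)\prod_{i<j}\gamma(p_ia_j)\prod_i\psi\Bigl(\frac{p_i}{a_i}\Bigr)\Bigl|\frac{p_i}{a_i}\Bigr|^{1/2},\qquad
J(a,p)=J^0(a,p)\prod_{i<n}\psi\Bigl(-\frac{a_{i+1}}{p_i}\Bigr).
\]
Let $\mathcal J^0$ and $\mathcal J$ be the corresponding operators on $C_c^\infty(T)$. Put $b_i=1/a_i$. After removing the factors $\varrho(a)$, $|\det p|^{1/2}$ and $|\det b|^{1/2}$, the operator $\mathcal J$ becomes
\begin{equation}\label{fact}
\phi\mapsto\check\phi=\mathsf F_1\mathsf M_1\mathsf F_2\cdots\mathsf M_{n-1}\mathsf F_n\,\phi\qquad\text{on }L^2(F^n).
\end{equation}
Here $\mathsf F_i$ is the Fourier transform from $p_i$ to $b_i$, and $\mathsf M_i$ is multiplication by $\psi(-1/(p_ib_{i+1}))\prod_{j>i}\gamma(p_ib_j)$. Thus $\mathcal J$ extends to a unitary operator on $L^2(T)$.

\begin{proposition}\label{inv}
Each of $L^2(X)$ and $L^2(Y)$ carries an equivariant unitary operator $\cF$, given by \eqref{FX} and \eqref{FY}, such that $\cF\cS\subset\cS^+$ and $\cM(\cF)=\mathcal J$. On functions with regular support, $\Omega^0\cF=\mathcal J^0\Omega^0$.
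\end{proposition}

Since $\cM(\cF)$ is bounded, it is enough to compute it on functions with regular support.

\subsection{Symmetric matrices}
With $c_n=(\gamma_0^{-1}|2|^{1/2})^{n(n-1)/2}$, put
\begin{equation}\label{FX}
\cF\Phi(x)=c_n\varrho(x)\int_X\psi(\tr x^{-1}y)\,|\det x^{-1}y|^{(n+1)/4}\,\Phi(y)\,dy .
\end{equation}
This is the Fourier transform on symmetric matrices, followed by inversion and by multiplication by a function of modulus one. It is unitary and equivariant, and it maps $\cS$ into $\cS^+$.

Let $\Phi$ have regular support. In $\Omega\cF\Phi(a)$ we may integrate $u$ over a large compact subgroup of $N$ which is a box in the matrix coordinates. Write $y=p\cdot u'$ and $t=u'u^{-1}$. The phase is then $\tr(a^{-1}(p\cdot t))=\sum_{i\le j}p_it_{ij}^2/a_j$, and $\psi(u)^2=\psi(u')^2\psi(t)^{-2}$. By \eqref{gauss}, the integral over $t$ equals
\[
\prod_i\psi(p_i/a_i)\prod_{i<n}\psi(-a_{i+1}/p_i)\prod_{i<j}\gamma_0\gamma(p_ia_j)|2p_i/a_j|^{-1/2}.
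\]
Collecting the absolute values gives the kernel $J$. Without the character, the second product is absent and we get $J^0$. This is the formula of \cite{Of}.

\subsection{The metaplectic group}
Put $E=\sum E_{i,i+1}$, and let $C$ be the closed set of $h\in G$ with $h-E$ lower triangular. Put $w=w_{n-1}\cdots w_1$. Each $h\in C$ is the image of an element
\[
\bs(h)=\bar u\,e_n(\det h)\,w\,\bar u'\in\G,\qquad \bar u,\bar u'\in\bN .
\]
This element depends only on $h$, by uniqueness of unipotent lifts. The matrices $\mathsf c(x)=E+\sum x_iE_{i1}$ with $x_n\ne0$ represent $\bN\backslash C$. Define
\begin{equation}\label{FY}
\cF W(g)=\int W(\bs(\mathsf c(x))g)\,\psi(x_1)\,|x_n|^{-n/2}\,dx .
\end{equation}
For $W\in\cS(Y)$ the integrand has compact support. Multiplying $h$ on either side by $\bar u$ multiplies $\psi(\tr h)$ by $\psi(\bar u)$. So \eqref{FY} is the integral of $W(\bs(h)g)\psi(\tr h)|\det h|^{-n/2}$ over $\bN\backslash C$, and $\cF W$ has the same left equivariance as $W$. Clearly $\cF$ commutes with $R(\G)$.

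Almost every $h\in C$ is uniquely of the form $\bar u(d+E)$ with $d\in T$, and the Jacobian is $\prod|d_j|^{n-j}$. For $y\in F^{n-1}$ put $\mathsf b(y)=x_{n-1,n}(y_{n-1})\cdots x_{12}(y_1)$. Then $d+E=d\,\mathsf b(1/d_1,\dots,1/d_{n-1})$.

\begin{lemma}\label{cocycle}
$\bs(d+E)=\prod_i(d_i,-1)^{n-i}\;\bt(d)\,\mathsf b(1/d_1,\dots,1/d_{n-1})$.
\end{lemma}

\begin{proof}
We have $x_{i,i+1}(y)=x_{i+1,i}(1/y)w_i(y)x_{i+1,i}(1/y)$, and the word defining $w$ is reduced. Hence $\mathsf b(1/d_1,\dots,1/d_{n-1})$ lies in
\[
\bN\,w_{n-1}(1/d_{n-1})\cdots w_1(1/d_1)\,\bN=\bN\,\vartheta w\vartheta^{-1}\,\bN,
\]
where $\vartheta=e_n(\Delta_{n-1})\cdots e_2(\Delta_1)$ and $\Delta_r=\Delta_r(d)$. By \eqref{stein}, $w\vartheta w^{-1}=e_{n-1}(\Delta_{n-1})\cdots e_1(\Delta_1)$. So $\bs(d+E)=t_n\mathsf b(1/d_1,\dots,1/d_{n-1})$ with
\[
t_n=e_n(\Delta_n)\cdots e_1(\Delta_1)\,e_2(\Delta_1)^{-1}\cdots e_n(\Delta_{n-1})^{-1}.
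\]
Finally $t_n=e_n(\Delta_n)t_{n-1}e_n(\Delta_{n-1})^{-1}=(\Delta_{n-1},-1)e_n(d_n)t_{n-1}$.
\end{proof}

Identify $L^2(Y)$ with $L^2(T\times N)$ by $\Psi W(a,u)=\kappa(a)\delta(a)^{1/2}W(\bt(a)u)$. Put $p=da$. Lemma~\ref{cocycle} and the product rule for $\bt$ contribute the factor
\[
\frac{\kappa(a)}{\kappa(p)}\prod_i(d_i,-1)^{n-i}\prod_{i<j}(d_i,a_j)
=\frac{\kappa(p)}{\kappa(a)}\prod_{i<j}(p_i,a_j)(a_i,a_j)=\varrho(a)\prod_{i<j}\gamma(p_ia_j).
\]
We obtain the absolutely convergent formula
\begin{equation}\label{big}
\Psi\cF W(a,u)=\int_TJ^0(a,p)\,\Psi W\bigl(p,\mathsf b(a_2/p_1,\dots,a_n/p_{n-1})u\bigr)\,d^\times p .
\end{equation}

For $W$ with regular support, this is \eqref{fact} with $\psi(-1/(p_ib_{i+1}))$ replaced by left translation by $x_{i,i+1}(1/(p_ib_{i+1}))$ on $L^2(N)$. So on such $W$ the operator $\cF$ agrees with a unitary operator. It does so on all of $\cS(Y)$: cut $W$ off to the set $\min|\Delta_r|\ge\varepsilon$ and use dominated convergence in \eqref{big}. Integrating \eqref{big} over $u$, with or without $\psi(u)$, gives the kernels $J$ and $J^0$.

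It remains to control supports. In the unramified case, define a $K$-invariant vector $W^+\in\cS^+$, supported on $\bN e_n(F^\times)K$, by $W^+(e_n(t))=|t|^{n/2}1_\cO(t)$.

\begin{lemma}\label{support}
If $W\in\cS(Y)$, then $\cF W\in\cS^+$. In the unramified case, $\cF W^+(\bt(a))\ne0$ implies $|a_i|\ge1$ for all $i$.
\end{lemma}

\begin{proof}
The case $n=1$ is clear. Suppose that $n\ge2$ and $\cF W(\bt(a))\ne0$. Smoothness bounds the ratios $|a_{i+1}/a_i|$, by $1$ in the case of $W^+$. So it suffices to bound $|a_n|^{-1}$, by $1$ in the case of $W^+$. The first assertion then follows from the Iwasawa decomposition.

The integral \eqref{FY} converges absolutely for $W^+$ too, since $x$ is bounded on the support of the integrand. Write $x=(x',t)$, so that $\bs(\mathsf c(x))=e_n(t)\bs(\mathsf c(x',1))$. Decompose $\bs(\mathsf c(x',1))\bt(a)=\bar u\,\bt(b)k$ with $k$ above $K$. Up to a constant, the integral over $t$ is
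\[
\int\psi(-t\bar u_{n,n-1})\,W(e_n(t)\bt(b)k)\,|t|^{-n/2}\,dt .
\]
It vanishes unless $b_{n-1}^{-1}$ and $\bar u_{n,n-1}/b_n$ are bounded. For $W^+$ it vanishes unless both are integral. Up to sign, these are the non-zero entries of column $n-1$ of $(\bar ub)^{-1}$. So column $n-1$ of $(\mathsf c(x',1)a)^{-1}$ is bounded, respectively integral. That column is ${}^t(0,\dots,0,a_n^{-1})$.
\end{proof}

This proves Proposition~\ref{inv}. It follows that for $\theta_1,\theta_2\in C_c^\infty(F^\times)$, viewed as functions of the determinant, the operators $\theta_1\cF\theta_2$ preserve $\cS(X)$ and $\cS(Y)$ and preserve matching.

\section{Transfer of orbital integrals}\label{transfer}

\subsection{Smooth functions}

\begin{proposition}\label{smooth}
$\Omega\cS(X)=\Omega\cS(Y)$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Let $0<r<n$, and consider functions supported where $\Delta_r\neq0$. Integration over the unipotent radical of the parabolic subgroup of type $(r,n-r)$ maps them onto $\cS(X_r)\otimes\cS(X_{n-r})$, respectively onto $\cS(Y_r)\otimes\cS(Y_{n-r})$. For $a=(a',a'')$ we have $\bt(a)=\bt(a'')\bt(a')$ and $\kappa(a)=\Gamma(a')^{n-r}\kappa(a')\kappa(a'')$, and $\Gamma$ is a locally constant invariant function on $X_r$. By induction, all these functions have matches.

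Now let $\xi$ be a linear form on $\cS(X)$ or $\cS(Y)$ that kills every function having a match. We must show that $\xi=0$. It is $(N,\chi)$-equivariant and supported on the set $\Delta_1=\dots=\Delta_{n-1}=0$, and so is every $\xi\circ\theta_1\cF\theta_2$.

On both spaces, the $N$-orbits that carry an equivariant measure are those of the block diagonal matrices whose blocks are scalar multiples of antidiagonal permutation matrices \cite{J2,Of}. The only ones in our set are the orbits of $zw_0$, $z\in F^\times$. Let $\xi_z$ be their equivariant measures. By the localization principle \cite[6.9]{BZ1}, $\xi=\int\xi_z\,d\lambda(z)$ for a distribution $\lambda$ on $F^\times$.

On $Y$, formula \eqref{FY} shows that $\xi_z\circ\cF$ is a non-zero measure on $\bN\backslash zCw_0$. On $X$, the inverses $x'$ of the points of the orbit fill the affine space where $x'_{ij}=0$ for $i+j>n+1$ and $x'_{ij}=z^{-1}$ for $i+j=n+1$. On it, $\psi(u)^2=\psi(-z\sum_{i+j=n}x'_{ij})$. So $\xi_z\circ\cF$ is a non-zero measure on the set where $y_{ij}=0$ for $i+j<n$ and $y_{ij}=z$ for $i+j=n$.

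In both cases these measures vary smoothly with $z$. On their supports, $\Delta_{n-1}=\pm z^{n-1}\ne0$ and $z$ is the entry $(1,n-1)$. Since $\xi\circ\theta_1\cF\theta_2$ vanishes where $\Delta_{n-1}\ne0$, we get $\lambda=0$.
\end{proof}

\subsection{The unit element}
For the rest of this section the situation is unramified. Supports of $L^2$ functions are essential supports.

\begin{lemma}\label{uncert}
Let $0\ne\phi\in L^2(F^n)$. Assume that the products $p_1\cdots p_r$ are bounded on the support of $\phi$, and the products $b_r\cdots b_n$ on that of $\check\phi$. Assume also that $\val(p_1\cdots p_n)\ge m$ and $\val(b_1\cdots b_n)\ge-m$ there. Let $\alpha$ and $\beta$ be the least valuations of $p_1$ and of $b_n$ on these supports. Then $n\alpha\le m$ and $n\beta\le-m$.
\end{lemma}

\begin{proof}
If a non-zero function on $F$ is supported in $\fp^i$ and its Fourier transform in $\fp^j$, then $i+j\le0$. If $i+j=0$, the function is constant on $\fp^i$. This settles $n=1$.

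Let $n\ge2$, and put $\phi'=\mathsf F_2\mathsf M_2\cdots\mathsf F_n\phi$, so that $\check\phi=\mathsf F_1\mathsf M_1\phi'$. The one-variable statement in $p_1$ gives $\val(b_2\cdots b_n)\ge\alpha-m$ on the support of $\phi'$. Apply induction to a non-zero slice $\phi(p_1,\cdot)$ with $\val p_1=\alpha$. We get $(n-1)\beta\le\alpha-m$.

The inverse of \eqref{fact} has the same form, with $\psi^{-1}$ and with the variables reversed. So also $(n-1)\alpha\le\beta+m$. Hence $\alpha'=n\alpha-m$ and $\beta'=n\beta+m$ satisfy $(n-1)\beta'\le\alpha'$ and $(n-1)\alpha'\le\beta'$. This finishes the proof if $n\ge3$.

If $n=2$, then $\beta=\alpha-m$, and we must show that $\alpha+\beta\le0$. For $\val y=\beta$ and $x\in\fp^\alpha$, the case of equality above gives
\[
\phi'(x,y)=c(y)\,\psi(1/(xy))\,\gamma(xy)^{-1},\qquad c\ne0 .
\]
If $\val x=\alpha+1$, then $\phi(x,\cdot)$ is supported in $\fp^{-\beta-1}$, so $\phi'(x,\cdot)$ is invariant under $\fp^{\beta+1}$. As $q>2$, we can choose two such elements $x,x'$ with $\val(1/x-1/x')=-\alpha-1$. Then $\psi((1/x-1/x')/y)$ is constant on some coset $y(1+\fp)$ with $\val y=\beta$. This forces $\alpha+\beta\le0$.
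\end{proof}

Let $\Phi^+$ be $\nu^{(n+1)/4}$ times the characteristic function of the integral matrices in $X$. Let $\Phi^\circ$ and $W^\circ$ be the restrictions of $\Phi^+$ and $W^+$ to $|\det|=1$.

\begin{proposition}\label{unit}
$\Omega\Phi^+=\Omega W^+$. In particular $\Phi^\circ$ matches $W^\circ$.
\end{proposition}

\begin{proof}
For $n=1$ both sides are $|a|^{1/2}1_\cO(a)$. Let $n\ge2$. Both sides vanish unless all $\Delta_r(a)$ are integral. If $|a_1|=1$, the first row of $u$ in \eqref{Omega} must be integral, and both sides reduce to those of rank $n-1$ at $(a_2,\dots,a_n)$. By induction, their difference $\varphi$ is supported where $\val a_1\ge1$.

The function $\cF\Phi^+$ is supported where $x^{-1}$ is integral. By this and Lemma~\ref{support}, all the products $(a_r\cdots a_n)^{-1}$ are integral on the support of $\mathcal J\varphi=\Omega\cF\Phi^+-\Omega\cF W^+$. Lemma~\ref{uncert} with $m=0$ gives $\varphi=0$.
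\end{proof}

\subsection{The Hecke algebra}
A spherical Hecke operator $h$ of $G$ has a Satake transform $\hat h\in\mathbb C[Z_1^{\pm1},\dots,Z_n^{\pm1}]^{S_n}$. The Satake isomorphism for $\G$ \cite{Mc} gives a genuine Hecke operator $\tilde h$ with the same transform, where $Z_i$ now stands for $e_i(\varpi^2)$. Let $Z_i$ act on functions on $T$ by $a_i\mapsto\varpi^2a_i$. On $K$-invariant functions, the Iwasawa decomposition gives
\begin{equation}\label{satake}
\Omega^0R(h)\Phi=\hat h(Z)\,\Omega^0\Phi,\qquad\Omega^0R(\tilde h)W=\hat h(Z)\,\Omega^0W .
\end{equation}
Let $K'\subset K$ be the subgroup where the determinant is a square.

\begin{lemma}\label{inj}
The maps $\Omega$ and $\Omega^0$ are injective on $\cS(X)^K$ and on $\cS(Y)^{K'}$.
\end{lemma}

\begin{proof}
Each orbit of $K$ on $X$ contains a diagonal $a$ with increasing valuations, and each orbit of $K'$ on $Y$ contains a diagonal $a$. Choose such an $a$ in the support with $(\val a_i)_i$ lexicographically least. If the translate of $a$ by $u\in N$ lies in the orbit of $a'$, comparing minors gives $\val\Delta_r(a')\le\val\Delta_r(a)$ for all $r$. Equality for all $r$ forces $u\in N(\cO)$. So only $N(\cO)$ contributes to \eqref{Omega} at $a$, and the integral is non-zero.
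\end{proof}

\begin{proposition}\label{hecke}
$R(h)\Phi^\circ$ matches $R(\tilde h)W^\circ$ for every $h$.
\end{proposition}

\begin{proof}
On either space, write $x$ for the output variable of $\cF$ and $y$ for its input variable. Let $\cB_j$ be obtained by multiplying the kernel of $\cF$ by $\gamma(\det x)^{-1}$ and restricting it to $\val(\det y/\det x)=j$. Let $\cB'_j$ be obtained by multiplying further by $q^{j/2}(\det x,\det y)$. On a given function these are finite sums of operators $\theta_1\cF\theta_2$. So they preserve matching, and they preserve $\cS(X)^K$ and $\cS(Y)^{K'}$. Define $\cB_j^0$ and $\cB_j'^0$ from $J^0$ in the same way, restricting moreover to $|p_i/a_i|\le q$ for all $i$. These last kernels are compactly supported in $p/a$.

\emph{Step 1: $\Omega^0\cB_j=\cB_j^0\Omega^0$ on functions invariant under $T(1+\fp)$, and likewise for $\cB'_j$.} Let $\mathcal D$ be the difference of the two sides, composed with averaging over $T(1+\fp)$. It is $N$-invariant. It kills functions with regular support, by Proposition~\ref{inv} and because the shells $|p_i/a_i|>q$ contribute zero. On $Y$ this suffices, since the other Bruhat cells carry no $N$-invariant distribution.

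On $X$ we add the finitely many other orbits of $TN$ one at a time. Each contains a monomial matrix with $x_{il}\ne0$ for some $i<l$. That matrix is fixed by the diagonal element with $\varpi$ in place $i$, $\varpi^{-1}$ in place $l$, and $1$ elsewhere. This element therefore acts by a non-zero scalar on the $N$-coinvariants of the orbit. So, at this stage, $\mathcal D\Phi$ is an eigenfunction of $Z_iZ_l^{-1}$ with non-zero eigenvalue. Since $\Delta_i$ is bounded on its support, $\mathcal D\Phi=0$.

\emph{Step 2: the composite.} We have $(\det x,\det a)\Gamma(x)^n\Gamma(a)^n=\prod_{i,l}\gamma(a_ix_l)$. Hence the kernel of $\sum\cB_{j'}'^0\cB^0_j$ at $(x,p)$ is the integral over $a$ of
\[
\prod_{i<l}\frac{\gamma(p_ia_l)}{\gamma(x_ia_l)}\ \prod_i\gamma(a_i/x_i)^{-1}\psi(a_i/x_i)\cdot\psi(p_i/a_i)|p_i/a_i|^{1/2},
\]
subject to $|a_i/x_i|\le q$ and $|p_i/a_i|\le q$. We apply it to functions invariant under $T(\cO)^2$. The integral over $a_1$ is then the convolution of two measures on $F^\times/\cO^{\times2}$. Their Mellin transforms at a character with value $y$ at $\varpi$ are Gauss sums and geometric series:
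\[
\begin{array}{c|cc}
&\text{unramified character}&\text{ramified character}\\\hline
\psi(d)|d|^{1/2}&\dfrac{1-q^{-1/2}y^{-1}}{1-q^{-1/2}y}&\gamma(\varpi)y^{-1}\\[3mm]
\gamma(d)^{-1}\psi(d)&\dfrac{(1+q^{-1/2}y^{-1})(1-q^{-1/2}y)}{1-y^2}&\dfrac{y-q^{-1}y^{-1}}{\gamma(\varpi)(1-y^2)}
\end{array}
\]
In both columns the product is $(1-q^{-1}y^{-2})/(1-y^2)$. So the convolution is supported on the squares. The factors $\gamma(p_1a_l)/\gamma(x_1a_l)$ are then equal to $1$, and we may go on to $a_2,\dots,a_n$. Thus $\sum\cB_{j'}'^0\cB_j^0$, taken over $j+j'=2m$ with $j,j'\ge-n$, is the term $\hat h_m$ of degree $m$ in
\[
\prod_i\frac{1-q^{-1}Z_i^{-1}}{1-Z_i}=\frac{(-q)^{-n}}{Z_1\cdots Z_n}\exp\sum_{r\ge1}\frac{1-q^r}{r}\sum_iZ_i^r .
\]

\emph{Step 3.} By \eqref{satake} and Lemma~\ref{inj}, the corresponding sum $\sum\cB'_{j'}\cB_j$ equals $R(h_m)$ on $\cS(X)^K$ and $R(\tilde h_m)$ on $\cS(Y)^K$. So these Hecke operators preserve matching of $K$-invariant functions. So do the central translations $(Z_1\cdots Z_n)^{\pm1}$. By the last formula they generate the Hecke algebra, and Proposition~\ref{unit} concludes the proof.
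\end{proof}

\section{Globalization}\label{global}

Let $k$ be a number field and $\psi$ a non-trivial character of $\A/k$. The cover $\G(\A)$ splits over $G(k)$, the lift of $a\in T(k)$ being $\prod_w\bt(a_w)$. Let $A=\mathbb R_{>0}$ be embedded centrally at infinity. Put $[G]=AG(k)\backslash G(\A)$, and define $[\G]$ likewise. For pure tensors $\Phi$ and $W$, set
\[
\Theta_\Phi(g)=\int_A\sum_{x\in X(k)}\Phi(t\,x\cdot g)\,d^\times t,\qquad
\Theta_W(g)=\int_A\sum_{y\in Y(k)}W(tyg)\,d^\times t .
\]
The second function has compact support on $[\G]$. On either group put $\Lambda(\varphi)=\int_{N(k)\backslash N(\A)}\varphi(u)\chi(u)^{-1}du$. Suppose that the archimedean components have regular support. Unfolding, and using the product formula for $\kappa$, we get
\begin{equation}\label{geom}
\Lambda(\Theta_\Phi)=\int_A\sum_{a\in T(k)}\Omega\Phi(ta)\,d^\times t,\qquad
\Lambda(\Theta_W)=\int_A\sum_{a\in T(k)}\Omega W(ta)\,d^\times t .
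\end{equation}

Let $D$ be the Hecke operator with $\hat D=\prod_{i\ne j}(Z_i-qZ_j)$. Call $(\Phi,W)$ \emph{admissible} if:
\begin{itemize}
\item its components match everywhere, and have regular support at infinity;
\item it equals $(\Phi^\circ,W^\circ)$ outside a finite set $S$ that contains all places that are not unramified;
\item it equals $(R(D)\Phi^\circ,R(\tilde D)W^\circ)$ at some unramified place $v_0\in S$.
\end{itemize}

\begin{lemma}\label{decay}
For admissible data, $\Theta_\Phi$ and its derivatives are rapidly decreasing on $[G]$.
\end{lemma}

\begin{proof}
These functions have uniform moderate growth. By \cite[I.2.10]{MW}, it suffices to show that on a Siegel domain the constant term along the stabilizer of $V_r=k^r$ vanishes when the $r$-th simple root is large. Let $U$ be the unipotent radical. The constant term is a sum of integrals of $\Phi$ over orbits $x\cdot U(\A)g$, with $x\in X(k)$. The terms with $\Delta_r(x)\ne0$ vanish in that range, by the product formula. We show that the other terms vanish identically, by looking at the place $v_0$.

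Let $V_0$ be the radical of $x$ on $V_r$, of dimension $s\ge1$. Let $LU'$ be the stabilizer of the flag $V_0\subset V_r\subset V_0^\perp$. The group $U'\cap O(x)$ is the unipotent radical of the stabilizer of $V_0$ in $O(x)$, and it surjects onto $U'/U$. So the integral over the $U$-orbit equals the integral over the $U'$-orbit.

Choose $L$ adapted to a Witt decomposition, so that $L\cap O(x)$ contains the elements $(g,1,1,{}^tg^{-1})$, $g\in GL_s$. On them, the square root of the modulus of $U'$ is $|\det g|^{n-s}$, and the modulus of $U'\cap O(x)$ is $|\det g|^{n-s-1}$. Hence the normalized integral, as a function on $L$, transforms on the left by $|\det g|$. On spherical functions with this property, the Hecke algebra of $L$ acts through the quotient in which the Satake parameters of the last block are $q$ times those of the first. The image of $\hat D$ in this quotient is zero.
\end{proof}

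The Hecke algebra outside $S$ acts by commuting normal operators on the vectors of fixed level in $L^2([G])$ and, through $h\mapsto\tilde h$, in $L^2([\G])$. Let $\mathrm{pr}_E$ be the spectral projection attached to a Borel set $E\subset\prod_{w\notin S}(\mathbb C^\times)^n/S_n$. These projections commute with archimedean derivatives, and $\Lambda$ is continuous for a Sobolev norm. So
\[
m_\Phi(E)=\Lambda(\mathrm{pr}_E\Theta_\Phi),\qquad m_W(E)=\Lambda(\mathrm{pr}_E\Theta_W)
\]
are complex measures with compact support. By the spectral decomposition \cite[VI]{MW}, which includes covers, each is carried by the Satake parameters of automorphic representations of its group.

\begin{proposition}\label{measures}
For admissible data, $m_\Phi=m_W$.
\end{proposition}

\begin{proof}
By Proposition~\ref{hecke} and \eqref{geom}, the two measures give the same integral to every $\hat h$. Both supports lie in the set where $\bar c_w=c_w^{-1}$ as multisets, for all $w$. On that set the $\hat h$ separate points and are stable under complex conjugation. Apply the Stone--Weierstrass theorem.
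\end{proof}

\begin{lemma}\label{isolate}
Fix a finite place $v$, finitely many test functions at $v$ on either space, and a non-empty open set $\mathcal U\subset T(k_v)$. There exist $a\in T(k)\cap\mathcal U$, a constant $c\neq0$, and data away from $v$ that satisfy the conditions of admissibility, with the following property. For each of the given functions, the expression \eqref{geom} is $c$ times its Kloosterman integral at $a$.
\end{lemma}

\begin{proof}
Choose an unramified place $v_0\ne v$. By \eqref{satake}, $\Omega^0R(D)\Phi^\circ\ne0$, as one sees from the lexicographically least term. So $\Omega R(D)\Phi^\circ\neq0$ by Lemma~\ref{inj}. By weak approximation, choose $a\in T(k)\cap\mathcal U$ at which this last function is non-zero.

Take $S$ so large that $a\in T(\cO_w)$ for $w\notin S$, and that $S$ contains a third finite place $v_1$. At the places of $S$ other than $v$ and $v_0$, take matching functions with regular support whose Kloosterman integrals are non-negative, and positive at $a$. Only finitely many rational points contribute to \eqref{geom}. Shrink the support at $v_1$ to exclude all of them but $a$.
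\end{proof}

\section{The Shimura correspondence}\label{shimura}

We isolate a local component by means of Harish-Chandra's $\mu$-functions, a device used in \cite{GI}. As in \cite[Section 2]{Du}, we fix a number field $k$ with a single place $v$ above $p$ and $k_v=F$, and we separate places by their incommensurable periods.

\subsection{Cuspidal supports and $\mu$-functions}
Let $M=\prod G_{m_i}$ be a Levi subgroup and $\Sigma$ an irreducible genuine representation of $\widetilde M$. The elements of square determinant in one block commute with the other blocks. By Clifford theory, the constituents of $\Sigma$ restricted to $\G_{m_i}$ lie in one class modulo quadratic twists. These classes, the \emph{factors} of $\Sigma$, determine $\Sigma$ up to a quadratic character of $M$. We define $\supp\sigma$ as the sum of the factors of the cuspidal datum of $\sigma$.

For $M=G_m\times G_{m'}$, let $\mu(s,\Sigma)^{-1}$ be the scalar by which the composite of the two standard intertwining operators acts on the representation induced from $\Sigma\otimes(\nu^s\otimes1)$. The function $\mu(s,\Sigma)$ is rational in $q^{-s}$, and it depends only on the factors of $\Sigma$. Indeed, it is unchanged by twisting by a character of the ambient group. Moreover, by \eqref{stein}, conjugation by $\bt(z1_m,1_{m'})$ twists $\Sigma$ by $(z,\det g_1)(z,\det g)^m$, so twists of a single block do not matter either.

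By the product formula (\cite[IV.3]{Wa}, and \cite{Li} for covers), the order of $\mu(s,\Sigma)$ at $s=0$ is a bilinear function of the supports of the two factors. This defines a bilinear form $\langle\cdot,\cdot\rangle$ on $\mathbb Z[\widetilde\cP]$.

The same construction gives a form on $\mathbb Z[\cP]$. For $\rho,\rho'\in\cP$, Shahidi's formula \cite{Sh} shows that $\langle\rho,\rho'\rangle$ is $2$ if $\rho'=\rho$, is $-1$ if $\rho'=\rho\nu^{\pm1}$, and is $0$ otherwise. So, for the norm that makes $\cP$ orthonormal,
\begin{equation}\label{pos}
\langle B,B\rangle=\|B-B\nu\|^2>0\qquad(0\ne B\in\mathbb Z[\cP]).
\end{equation}

An \emph{automorphic datum} $\Xi$ is a finite formal sum of cuspidal representations, not necessarily unitary, either all of groups $G_m(\A)$ or all of groups $\G_m(\A)$. It has a support $\Xi_v$ at $v$, and a family $c(\Xi)$ of Satake parameters at almost all places. Every automorphic representation has the same support at $v$ and the same parameters as some datum. For $\G$, one sees this by restricting the cusp forms on $\widetilde M(\A)$ to each block and projecting to an irreducible cuspidal representation.

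\begin{lemma}\label{rigid}
For two data $\Xi,\Xi'$ of the same kind, $\langle\Xi_v,\Xi'_v\rangle$ depends only on $c(\Xi)$ and $c(\Xi')$. The rule is the same for both kinds.
\end{lemma}

\begin{proof}
The rule will be bilinear, so let $\Xi$ and $\Xi'$ be cuspidal, with parameters $c$ and $c'$. There is a cuspidal representation $\Sigma$ of the corresponding Levi subgroup whose local factors are those of $\Xi$ and $\Xi'$. For the double cover this is Takeda's global metaplectic tensor product \cite{Ta}. For large $S$ put
\[
r(s)=\frac{L^S(s,c\otimes c'^{-1})}{L^S(1+s,c\otimes c'^{-1})}\cdot\frac{L^S(-s,c^{-1}\otimes c')}{L^S(1-s,c^{-1}\otimes c')} .
\]
By the Gindikin--Karpelevich formula \cite[I.2.4]{KP} and the continuation and functional equation of global intertwining operators \cite[IV.1]{MW}, each quotient is meromorphic and
\[
\prod_{w\in S}\mu(s,\Sigma_w)=r(\varepsilon s)
\]
up to a constant. Here $\varepsilon=1$ for linear data and $\varepsilon=2$ for genuine data.

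The archimedean factors are quotients of products of Gamma functions, so their zeros and poles have bounded imaginary part. If $w$ lies above a prime $\ell\neq p$, the divisor of $\mu(s,\Sigma_w)$ is supported on finitely many cosets of $2\pi i\mathbb Z/\log\ell$. Each coset meets $2\pi i\mathbb Z/\log p$ at most once. Since $\mu(s,\Sigma_v)$ has period $2\pi i/\log p$, its order at $0$ is the order of $r$ at $4\pi ij/\log p$ for all large integers $j$.
\end{proof}

\subsection{Construction of the map}
Call $(\widetilde B,B)\in\mathbb N[\widetilde\cP]\times\mathbb N[\cP]$ a \emph{global pair} if it consists of the supports at $v$ of a genuine datum and a linear datum with the same parameters. Global pairs are stable under addition and under twisting by $(\nu^s,\nu^{2s})$.

\begin{lemma}\label{exist}
Every $\rho\in\widetilde\cP$ is the first member of a global pair.
\end{lemma}

\begin{proof}
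Genuine supercuspidal representations are generic \cite[I.5]{KP}. By Lemma~\ref{coinv}, the Bernstein component of $\rho$ in $\cS(Y)$ therefore contains some $W_v$ with $\Omega W_v\ne0$. By Proposition~\ref{smooth} and Lemma~\ref{isolate}, we can complete it to an admissible pair with $\Lambda(\Theta_W)\ne0$.

The non-zero measure $m_W$ is carried by the parameters of automorphic representations whose component at $v$ is an unramified twist of $\rho$. By Proposition~\ref{measures}, it is also carried by the parameters of automorphic representations of the linear group. So these two sets of parameters meet.
\end{proof}

By Lemma~\ref{rigid}, any two global pairs satisfy $\langle\widetilde B,\widetilde B'\rangle=\langle B,B'\rangle$. If $(\widetilde B,B)$ and $(\widetilde B,B')$ are both global pairs, it follows that $\langle B-B',B-B'\rangle=0$. So $B=B'$ by \eqref{pos}.

With Lemma~\ref{exist}, this shows that the global pairs form the graph of an additive map $\Sh$, which preserves the two forms. This proves Theorem~\ref{D} for our field $k$. Independence of $k$ is shown at the end of this section.

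\begin{lemma}\label{near}
Attach $\Xi_v$ to a linear datum $\Xi$, and $\Sh(\Xi_v)$ to a genuine one. This element of $\mathbb N[\cP]$ depends only on $c(\Xi)$.
\end{lemma}

\begin{proof}
For two data of different kinds this is the definition of $\Sh$. For two data of the same kind, the difference $B$ of the attached elements has $\langle B,B\rangle=0$, by Lemma~\ref{rigid} and because $\Sh$ preserves the forms. So $B=0$.
\end{proof}

\subsection{Bernstein centres}
The Bernstein centre of $\G$ is the ring of regular functions on the variety of cuspidal data \cite{BD}. Since $\Sh$ is additive and compatible with unramified twists, $z^\sharp$ is such a function.

\begin{proof}[Proof of Theorem~\ref{C}]
We may assume that $\psi$ is the component at $v$ of a global character. Indeed, this holds for $\psi(t\,\cdot)$ with $t$ a suitable square. Up to constants, that change of character amounts to translating $\Phi$ and $f$ by diagonal matrices with square entries, and translations commute with the centres.

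Let $\Phi_v$ match $W_v$, and let $\mathcal U\subset T$ be open and non-empty. Apply Lemma~\ref{isolate} to $z\Phi_v$ and $z^\sharp W_v$. Use the resulting data away from $v$ to complete $(\Phi_v,W_v)$ to an admissible pair $(\Phi,W)$.

By Lemma~\ref{near}, there is a single function $\zeta$ of the Satake parameters by which $z$ acts on the constituents of $L^2([G])$ and $z^\sharp$ acts on those of $L^2([\G])$. These constituents form countably many continuous families. So the graph of $\zeta$ is $\sigma$-compact, and $\zeta$ is Borel. It is bounded at our fixed level. Proposition~\ref{measures} now gives
\[
\Lambda(\Theta_{z\Phi})=\int\zeta\,dm_\Phi=\int\zeta\,dm_W=\Lambda(\Theta_{z^\sharp W}).
\]
By Lemma~\ref{isolate}, $\Omega z\Phi_v$ and $\Omega z^\sharp W_v$ agree at a point of $\mathcal U$. They are locally constant and $\mathcal U$ is arbitrary, so they are equal.
\end{proof}

Theorem~\ref{C} gives
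\begin{equation}\label{eigen}
\beta_\sigma(z\Phi)=z(\Sh(\sigma))\,\beta_\sigma(\Phi)
\end{equation}
for every irreducible unitary $\sigma$. For supercuspidal $\sigma$, the map $\beta_\sigma$ is non-zero by Proposition~\ref{smooth}. So \eqref{eigen} determines $\Sh$ in purely local terms. Hence $\Sh$ does not depend on $k$, and the proof of Theorem~\ref{D} is complete.

\section{Plancherel formulas}\label{planch}

\subsection{The explicit and abstract formulas on $X$}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Formula \eqref{pars}, Propositions~\ref{kuz} and~\ref{smooth}, and Tonelli's theorem give
\[
\|\Phi\|^2=\int_{\Temp(\G)}\int_{N\backslash P}\|\beta_\sigma(R(p)\Phi)\|_{HS}^2\,dp\,d\mu(\sigma).
\]
Polarization gives the formula of Theorem~\ref{B}. It remains to identify its terms.

Take an abstract decomposition $L^2(X)=\int^\oplus\pi\widehat\otimes M_\pi\,d\lambda(\pi)$ over the unitary dual of $G$. By Lemma~\ref{parseval}, almost every $\pi$ is $\tau$-isotypic for $P$. By Lemma~\ref{coinv} and uniqueness of Whittaker functionals, such a $\pi$ is generic and $\cM(\pi)=\mathbb C$. So it has a Whittaker functional $\omega_\pi$ with
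\[
\|\xi\|^2=\int_{N\backslash P}|\omega_\pi(\pi(p)\xi)|^2\,dp .
\]
Applying $\cM$ and using Proposition~\ref{kuz}, we get
\begin{equation}\label{two}
\int^\oplus M_\pi\,d\lambda(\pi)\simeq L^2(T)\simeq\int^\oplus\End(\Wh(\sigma))\,d\mu(\sigma).
\end{equation}

Let $z$ be supported on finitely many Bernstein components, so that it acts on $L^2(X)$ as a bounded normal operator. On the left of \eqref{two}, $\cM(z)$ is multiplication by $z(\pi)$. On the right it is multiplication by $z(\Sh(\sigma))$, by \eqref{eigen}. A generic representation is determined by its cuspidal support, so countably many such $z$ separate the generic representations.

By uniqueness of joint spectral measures, \eqref{two} therefore intertwines multiplication by $\varphi(\pi)$ with multiplication by $\varphi(\Sh(\sigma))$, for every bounded Borel function $\varphi$. In particular, $\Sh(\sigma)$ is unitary for almost every $\sigma$ with $\Wh(\sigma)\ne0$. We may thus tensor \eqref{two} with the measurable field of the representations $\pi$. This gives a unitary $G$-isomorphism
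\[
L^2(X)=\int^\oplus\pi\widehat\otimes M_\pi\,d\lambda(\pi)\simeq\int^\oplus\Sh(\sigma)\otimes\End(\Wh(\sigma))\,d\mu(\sigma),
\]
which is Theorem~\ref{A}.

Let $\Phi_\sigma$ be the components of $\Phi$ in this decomposition. By construction, $(\omega_{\Sh(\sigma)}\otimes1)(\Phi_\sigma)=\beta_\sigma(\Phi)$ for almost all $\sigma$. The null set can be taken independent of $\Phi$, because $\cS(X)$ has countable dimension. Hence $g\mapsto\beta_\sigma(R(g)\Phi)$ is the Whittaker function of $\Phi_\sigma$, and $(\Phi,\Phi)_\sigma=\|\Phi_\sigma\|^2$. This completes the proof of Theorem~\ref{B}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
Both sides are invariant under unramified twists, so let $\pi$ be unitary. Supercuspidal representations are projective and injective modulo the centre. So the left side is the multiplicity of the circle $\{\pi\nu^{it}\}$ in $L^2(X)$. By additivity of $\Sh$, only supercuspidal $\sigma$ can lift to this circle, and each circle $\{\sigma\nu^{it}\}$ that does so is a finite covering of it. The formula now follows from Theorem~\ref{A}.
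\end{proof}

\subsection{The formula on a single orbit}
The orbits of $G$ on $X$ are separated by the discriminant and by the Hasse invariant $\epsilon(x)=\prod_{i<j}(a_i,a_j)$. Both can be read on the metaplectic side. For a quadratic character $\eta$, multiplication by $\eta\circ\det$ on $X$ matches the same operation on $\G$.

For the Hasse invariant, lift transposition to the anti-automorphism with $x_{ij}(t)\mapsto x_{ji}(t)$. It sends $e_i(t)$ to $(t,-1)e_i(t)$. Multiplying it by $(\det g,-1)$ gives an anti-involution $\iota$ of $\G$ that fixes every $e_i(t)$. By \eqref{stein}, $\iota(\bt(a))=\epsilon(a)\bt(a)$. So if $\Phi$ matches $f$, then $\epsilon\Phi$ matches $f\circ\iota$. We obtain the following.

\begin{corollary}
In Theorem~\ref{A}, the summand $L^2(O(x)\backslash G)$ is the joint eigenspace of the operators on $\int^\oplus\End(\Wh(\sigma))\,d\mu(\sigma)$ induced by $f\mapsto(\eta\circ\det)f$ and by $f\mapsto f\circ\iota$, for the eigenvalues $\eta(\det x)$ and $\epsilon(x)$.
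\end{corollary}

\begin{thebibliography}{MaW}
\bibitem[BD]{BD} J. Bernstein, \emph{Le ``centre'' de Bernstein} (written by P. Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[BZ1]{BZ1} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[BZ2]{BZ2} J. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'ENS 10 (1977).
\bibitem[BP1]{BP1} R. Beuzart-Plessis, \emph{Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
\bibitem[BP2]{BP2} R. Beuzart-Plessis, \emph{Multiplicities and Plancherel formula for the space of nondegenerate Hermitian matrices}, J. Number Theory 230 (2022).
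\bibitem[De]{De} P. Delorme, \emph{Neighborhoods at infinity and the Plancherel formula for a reductive $p$-adic symmetric space}, Math. Ann. 370 (2018).
\bibitem[Do]{Do} V. C. Do, \emph{Le lemme fondamental m\'etaplectique de Jacquet et Mao en \'egales caract\'eristiques}, arXiv:1207.3007; \emph{Transfer factors for Jacquet--Mao's metaplectic fundamental lemma}, arXiv:1511.01692.
\bibitem[Du]{Du} N. Duhamel, \emph{Formule de Plancherel sur $GL_n\times GL_n\backslash GL_{2n}$}, arXiv:1912.08497.
\bibitem[FK]{FK} Y. Flicker and D. Kazhdan, \emph{Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).
\bibitem[J1]{J1} H. Jacquet, \emph{Repr\'esentations distingu\'ees pour le groupe orthogonal}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[J2]{J2} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).
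\bibitem[J3]{J3} H. Jacquet, \emph{Kloosterman identities over a quadratic extension}, Ann. of Math. 160 (2004); \emph{II}, Ann. Sci. \'ENS 38 (2005).
\bibitem[KP]{KP} D. Kazhdan and S. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
\bibitem[LO]{LO} E. Lapid and O. Offen, \emph{Explicit Plancherel formula for the space of symplectic forms}, arXiv:1909.11971.
\bibitem[Li]{Li} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II. Analyse harmonique locale}, Ann. Sci. \'ENS 45 (2012).
\bibitem[Mao]{Mao} Z. Mao, \emph{A fundamental lemma for metaplectic correspondence}, J. reine angew. Math. 496 (1998).
\bibitem[MaW]{MaW} Z. Mao and C. Wan, \emph{A local Fourier-transform proof of Offen's spherical transfer theorem}, arXiv:2610.40819.
\bibitem[Mc]{Mc} P. McNamara, \emph{Principal series representations of metaplectic groups over local fields}, in Progr. Math. 300, Birkh\"auser, 2012.
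\bibitem[Mi]{Mi} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton University Press, 1971.
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem[Of]{Of} O. Offen, \emph{Kloosterman--Fourier inversion for symmetric matrices}, Bull. Soc. Math. France 133 (2005).
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[Sh]{Sh} F. Shahidi, \emph{Fourier transforms of intertwining operators and Plancherel measures for $GL(n)$}, Amer. J. Math. 106 (1984).
\bibitem[Ta]{Ta} S. Takeda, \emph{Metaplectic tensor products for automorphic representations of $\widetilde{GL}(r)$}, Canad. J. Math. 68 (2016).
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra}, J. Inst. Math. Jussieu 2 (2003).
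\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'ENS 13 (1980).
\bibitem[Zou]{Zou} J. Zou, \emph{Supercuspidal representations of $GL_n(F)$ distinguished by an orthogonal involution}, arXiv:2011.07349.
\end{thebibliography}

\end{document}
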